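# The mass density controls the hard-sphere Boltzmann equation: a Prodi–Serrin criterion, unconditional relaxation in one dimension, and the Maxwellian front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic hard-sphere Boltzmann equation with arbitrarily large bounded data having polynomial velocity tails. In three dimensions, a solution cannot blow up while its mass density stays in $L^\beta_tL^q_x$ with $2/\beta+3/q=1$ and $q>3$. If the density stays bounded in $L^q_x$ for some $q>3$, the solution converges exponentially to the Maxwellian. No other a priori bound is assumed. In one space dimension we prove the required density bound for all data, so exponential relaxation holds unconditionally. We also show that the Gaussian tail forms behind a front located at $|v|=2\bar\rho t+O(1)$, where $\bar\rho$ is the mean density.

## 1. Introduction

Let $x\in\mathbb T^d=(\mathbb R/\mathbb Z)^d$ with $d\in\{1,2,3\}$, and let $v\in\mathbb R^3$. We regard functions on $\mathbb T^d$ as functions on $\mathbb T^3$ that are independent of the last $3-d$ variables. The hard-sphere Boltzmann equation is
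$$
\partial_tf+v\cdot\nabla_xf=\int_{\mathbb R^3}\int_{S^2}|v-w|\,\big(f(v')f(w')-f(v)f(w)\big)\frac{d\sigma}{4\pi}\,dw=Q^+(f,f)-\nu f. \tag{1.1}
$$
Here $v',w'=\frac12(v+w\pm|v-w|\sigma)$ and $\nu=\nu_f=\int|v-w|f(w)\,dw$. We write
$$
\langle v\rangle=\sqrt{1+|v|^2},\qquad \|f\|_k=\|\langle v\rangle^kf\|_{L^\infty},\qquad \rho=\int f\,dv,\qquad m_j=\int\langle v\rangle^jf\,dv .
$$

Throughout, $k>6$, $f_0\ge0$ and $0<\|f_0\|_k<\infty$. The datum may be large and discontinuous, and it may contain vacuum. After a Galilean transformation and a dilation of velocities, $f_0$ has the same mass, momentum and energy as
$$
M(v)=\bar\rho\,(2\pi)^{-3/2}e^{-|v|^2/2}.
$$
The number $\bar\rho>0$ is arbitrary, so every period and every Knudsen number is covered. We denote by $f$ the unique maximal mild solution with $\|f(t)\|_k$ locally bounded, and by $[0,T)$ its interval of existence (Lemma 2.2).

### Previous results

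**Large data in three dimensions.** DiPerna and Lions [8] constructed global renormalized solutions. Lions [15] proved that these converge along subsequences to Maxwellians, with no rate and with a possible loss of energy. Desvillettes and Villani [7] obtained almost exponential convergence, and Gualdani, Mischler and Mouhot [11] exponential convergence, assuming uniform bounds in high weighted Sobolev norms.

Recently He, Jiang, Kim, Lee and Park [12] proved uniform bounds and exponential convergence for cutoff hard potentials under the assumption
$$
\sup_t\int W(v)\sup_xf(t,x,v)\,dv<\infty,
$$
with $W$ at least $\langle v\rangle^2$. This is stronger than pointwise bounds on the mass and energy densities together.

For the non-cutoff equation, the theory of Imbert and Silvestre [13] assumes pointwise bounds on the mass, energy and entropy densities, and absence of vacuum. See also [10] for obstructions to blow-up by implosion.

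**Large data in one dimension.** The results of Biryuk, Craig and Panferov [2] and of Wynter [16] require truncated kernels. Zhu [17] recently proved global well-posedness for hard spheres, with the bound $\|f(t)\|_k\le\|f_0\|_ke^{C(1+t)}$. That work gives neither a bound uniform in time nor convergence to equilibrium.

**Tails.** For small perturbations of $M$ in $\mathbb R^3$, Lin, Wang and Wu [14] bounded the polynomially decaying part of the solution by $\langle v\rangle^{-k}e^{-\kappa\langle v\rangle\min(\langle v\rangle,t)}$ for a small $\kappa>0$. Their question, how a polynomial tail becomes Gaussian, is the starting point of this paper.

### New results

**Theorem 1 (Prodi–Serrin criterion).** *Let $d<q\le\infty$ and $\frac{d+1}{2\beta}+\frac dq=1$. If $T<\infty$, then*
$$
\int_0^T\|\rho(t)\|_{L^q}^\beta\,dt=\infty .
$$

For $d=3$ the condition reads $2/\beta+3/q=1$. It is critical for the energy-preserving symmetry $f\mapsto\lambda^{-2}f(\lambda^2t,\lambda x,v/\lambda)$ of the equation in $\mathbb R^3$, under which $\rho$ scales like a Navier–Stokes velocity. In particular, no singularity of temperature, bulk velocity or entropy can occur at bounded density.

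**Theorem 2 (relaxation).** *Suppose that $\sup_{t<T}\|\rho(t)\|_{L^q}<\infty$ for some $q>d$. Then $T=\infty$, and there are $C,\lambda>0$ such that, for all $t\ge0$ and almost all $(x,v)$,*
$$
|f(t,x,v)-M(v)|\le Ce^{-\lambda t}\Big(\langle v\rangle^4M(v)+\langle v\rangle^{-k}e^{-(\bar\rho t-C)_+\langle v\rangle}\Big), \tag{1.2}
$$
$$
f(t,x,v)\ge f_0(x-tv,v)\exp\Big(-\bar\rho t\sqrt{|v|^2+3}-C\langle v\rangle\Big). \tag{1.3}
$$
*In particular, $\|f(t)-M\|_k\le Ce^{-\lambda t}$.*

**Theorem 3 (unconditional relaxation).** *If $d=1$, then $\sup_{t<T}\|\rho(t)\|_{L^3}<\infty$ for every datum. Hence the conclusions of Theorem 2 hold for every datum.*

**Corollary 4 (the Maxwellian front).** *In the setting of Theorem 2 or Theorem 3, there is a constant $C$ with the following properties.*

1. *If $|v|\le2\bar\rho t-C$, then $|f/M-1|\le Ce^{-\lambda t/2}$.*
2. *Suppose that $f_0\ge c\langle v\rangle^{-k'}$ for some $c,k'>0$. If $|v|\ge2\bar\rho t+C$, then $\big|\log f+\bar\rho t|v|\big|\le C|v|$ and $f/M\ge e^{|v|}$.*

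The corollary follows from (1.2) and (1.3) by comparing $\bar\rho t|v|$ with $|v|^2/2$.

Constants may depend on the solution, and those in Theorem 2 are not constructive. For $d=2,3$ we do not prove that the density bound always holds.

Besides classical facts, we use two published theorems. Neither is needed for Theorem 1.

* **(L)** [15]. For a renormalized solution on the torus that satisfies the entropy inequality, every sequence $t_n\to\infty$ has a subsequence along which $f(t_n+\cdot)$ converges in $L^1((0,L)\times\mathbb T^3\times\mathbb R^3)$, for every $L$, to a Maxwellian independent of $(t,x)$.
* **(GMM)** [11, Theorem 1.1]. Consider a nonnegative datum with the conserved quantities of $M$ that is sufficiently close to $M$ in $L^1_vL^\infty_x(\langle v\rangle^3)$. It generates a global solution that converges exponentially to $M$ in that norm.

**Idea of the proof.** In a weighted $L^p$ estimate, the loss term absorbs collisions with much slower particles. The other collisions reduce to velocity averages, one for each dyadic relative speed. We cut each characteristic into *flights* of optical depth one. On a flight, the solution is dominated by a freely transported function whose norm is controlled by the loss term. An equidistribution estimate shows that most flights through any given point are short, even in the presence of vacuum. A Strichartz estimate on the short flights then closes the inequality with no Gronwall factor.

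## 2. Preliminaries

Pointwise statements about $f$ are understood almost everywhere. We use Carleman's representation, in the symmetric form
$$
Q^+(F,G)(v)=\frac1\pi\iint F(w)G(u)\,\delta\big((v-w)\cdot(v-u)\big)\,du\,dw=\frac1\pi\int F(w)\,\mathcal A_wG(v)\,dw .
$$
Here $\mathcal A_wG(v)=|v-w|^{-1}\int_{E}G$, and $E$ is the plane through $v$ orthogonal to $v-w$. We have $\frac1\pi\int\delta(\cdots)\,dv=|u-w|$. On the support of the delta function,
$$
|u-w|^2=|u-v|^2+|v-w|^2,\qquad |v|^2\le|u|^2+|w|^2 .
$$
Let $z=\min_{u\in E}\langle u\rangle$. For $j>2$,
$$
\int_E\langle u\rangle^{-j}=\frac{2\pi}{j-2}z^{2-j},\qquad z^2\ge\langle v\rangle^2-|w|^2,\qquad z\langle w\rangle\ge\langle v\rangle. \tag{2.1}
$$

For $F\ge0$ and small $\gamma>0$, symmetry gives $Q^+(F,F)\le Q_1+Q_2$, where $Q_i$ is twice the Carleman integral restricted to
$$
\mathcal R_1=\{\langle w\rangle\le\gamma\langle v\rangle\},\qquad
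\mathcal R_2=\{\langle u\rangle,\langle w\rangle>\gamma\langle v\rangle,\ |u-v|\le|w-v|\}.
$$
On $\mathcal R_1$ we have $|v-w|\ge(1-\gamma)\langle v\rangle$. Thus (2.1) gives, as $\gamma\to0$,
$$
\frac2\pi\langle v\rangle^j\mathcal A_w\langle\cdot\rangle^{-j}(v)\le\frac{4+o(1)}{j-2}|v-w|,\qquad \langle v\rangle\le(1+o(1))\langle u\rangle\quad\text{on }\mathcal R_1. \tag{2.2}
$$

Estimates like (a) below go back to Carleman and to Arkeryd [1]; compare [17, Lemma 4.1].

**Lemma 2.1.** *(a) For $j>6$ there is $\theta<1$ such that, for $F\ge0$,*
$$
\langle v\rangle^jQ^+(F,F)\le\|F\|_j\big(\theta\nu_F+Cm_1(F)\big).
$$
*(b) For $j>2$ and $3<p<\infty$,*
$$
|Q^+(F,G)|\le C\langle v\rangle^{2-j}\|\langle\cdot\rangle^jF\|_{L^p}\|\langle\cdot\rangle^jG\|_{L^p}.
$$

*Proof.* (a) For $Q_1$ use (2.2). In $Q_2$, the variable $u$ ranges over part of a disc of area $\pi|v-w|^2$. Hence
$$
\langle v\rangle^jQ_2\le2\gamma^{-j}\|F\|_j\int_{\langle w\rangle>\gamma\langle v\rangle}|v-w|F(w)\,dw\le C\|F\|_jm_1(F).
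$$

(b) Normalize $F_1=\langle\cdot\rangle^jF$ and $G_1=\langle\cdot\rangle^jG$ in $L^p$, and use $|F_1(w)G_1(u)|\le F_1(w)^2+G_1(u)^2$. By (2.1), the first term contributes at most
$$
C\langle v\rangle^{2-j}\int\frac{F_1(w)^2}{\langle w\rangle^2|v-w|}\,dw .
$$
The kernel is bounded in $L^{p/(p-2)}_w$, uniformly in $v$, because $1<p/(p-2)<3$. The second term is symmetric. ∎

The local theory is known (see [4, 17]). We recall it in the form we need.

**Lemma 2.2.** *There is a maximal nonnegative mild solution with $\|f(t)\|_k$ locally bounded. It is unique among mild solutions for which $\|m_3(|f|)(t)\|_{L^\infty_x}$ is locally bounded. If $T<\infty$, then $\int_0^T\|m_1(t)\|_{L^\infty_x}dt=\infty$.*

*Proof.* Let $N=\sup_{[t_0,t]}\|f\|_k$. Duhamel's formula with damping $\nu$ and Lemma 2.1(a) give
$$
N\le\|f(t_0)\|_k+\theta N+CN\int_{t_0}^t\|m_1\|_{L^\infty_x}. \tag{2.3}
$$

Replace the kernel by $\min(|v-w|,n)$. Since $|u-w|\ge|v-w|$ in the Carleman integral, Lemma 2.1(a) remains true with the truncated collision frequency. The truncated operator is bounded for $\|\cdot\|_k$, so iteration gives nonnegative local solutions $f_n$. By (2.3) and $m_1\le CN$, they are uniformly bounded on a time interval depending only on $\|f_0\|_k$.

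If $f\ge0$ and $f+e$ are solutions, conservation of mass and energy in a collision gives
$$
\frac d{dt}\iint\langle v\rangle^2|e|\le2\iint\langle v\rangle^2(f+|e|)\nu_{|e|}\le C\|m_3(f+|e|)\|_{L^\infty_x}\iint\langle v\rangle^2|e| .
$$
This proves uniqueness. It also shows that $(f_n)$ is Cauchy in $L^1(\langle v\rangle^2)$, because the truncation error tends to zero in that space when $k>6$. The continuation criterion follows from (2.3) with $t_0$ close to $T$. ∎

This solution conserves mass, momentum and energy. It satisfies the entropy inequality, as one sees by testing with $\log(f+\varepsilon M)$ and using Fatou's lemma. Hence the total entropy production is finite, and $f^K=\min(f,K)\mathbf 1_{|v|\le K}$ satisfies
$$
\lim_{K\to\infty}\ \sup_{t<T}\iint\langle v\rangle(f-f^K)\,dx\,dv=0. \tag{2.4}
$$
In particular, the families $\{f(t)\}$ and $\{\rho(t)\}$ are uniformly integrable.

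We also use two elementary facts. First,
$$
0\le F\le K\mathbf 1_{|v|\le K},\quad \int F\ge c_1>0\quad\Longrightarrow\quad\nu_F\ge c(K,c_1)\langle v\rangle. \tag{2.5}
$$
Second, for $n>3$ the image of $\langle v\rangle^{-n}dv$ under $v\mapsto sv \bmod\mathbb Z^3$ has density at most $C(1+s^{-3})$. Thus, for $b\ge1$,
$$
\int\langle v\rangle^{-n}|\phi(x-sv)|\,dv\le C(1+s^{-3/b})\|\phi\|_{L^b(\mathbb T^3)}. \tag{2.6}
$$

## 3. The main estimate

For the rest of the paper, fix $l\in(6,k)$ and $p\ge8$ such that
$$
(k-l)p\ge k,\qquad \frac4{l-2}+\frac2p<1,
$$
and put $g=\langle v\rangle^lf$. With $q,\beta$ as in Theorem 1, assume
$$
\Omega(\ell):=\sup_{I\subset[0,T),\ |I|\le\ell}\ \int_I\|\rho(t)\|_{L^q}^\beta\,dt\longrightarrow0\quad\text{as }\ell\to0, \tag{H}
$$
where $I$ ranges over intervals. Then $\Omega(\ell)\le C\ell$ for $\ell\ge1$. Condition (H) holds if $\rho\in L^\beta(0,T;L^q)$. It also holds if $\rho\in L^\infty(0,T;L^q)$.

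**Proposition 3.1.** *Under (H) there is $C_0$ such that, for all $0\le t_1<t_2<T$,*
$$
\mathcal D:=\|g(t_2)\|_{L^p}^p+\int_{t_1}^{t_2}\!\!\iint\nu g^p\,dx\,dv\,dt\le C_0\big(\|g(t_1)\|_{L^p}^p+t_2-t_1\big).
$$

Write $J=[t_1,t_2]$. All constants in this section are independent of $J$. The letter $r$ denotes an element of $2^{\mathbb Z}$, and
$$
A_r(w)=\{v:\ r\le|v-w|<3r\},\qquad\text{so that}\qquad\sum_rr\,\mathbf 1_{A_r(w)}(v)\le2|v-w|. \tag{3.1}
$$

### Reduction to velocity averages

**Lemma 3.2.** *There are $\theta<1$, $\gamma>0$ and $C$ such that, at each $(t,x)$,*
$$
\int\langle v\rangle^lQ^+(f,f)\,g^{p-1}dv\le\theta\int\nu g^p\,dv+C\,\mathcal E(t,x),
$$
*where*
$$
\mathcal E=\sum_rr^4\int_{\langle w\rangle\ge\gamma r/2}f(w)\Big(r^{-3}\int_{A_r(w)}g\,dv\Big)^pdw .
$$

*Proof.* In $Q_1$ use $g(u)g(v)^{p-1}\le\frac1pg(u)^p+g(v)^p$. Integrate the first term in $v$ and the second in $u$. By (2.2), the result is at most
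$$
\Big(\frac2p+\frac4{l-2}+o(1)\Big)\int\nu g^p .
$$
Fix $\gamma$ so that this coefficient is less than one.

In $Q_2$, fix $w$ and restrict to $r\le|v-w|<2r$. Then $u,v\in A_r(w)$, $\langle w\rangle\ge\gamma r/2$ and $\langle v\rangle^lf(u)\le\gamma^{-l}g(u)$.

In polar coordinates about $w$, the norm $\|\mathcal A_wh\|_{L^2}$ is the $L^2$ norm of the Radon transform of $h$. The Fourier slice theorem and Sobolev's inequality therefore give
$$
\|\mathcal A_wh\|_{L^2}=c\|h\|_{\dot H^{-1}}\le C\|h\|_{L^{6/5}}\le C|\{h\ne0\}|^{1/3}\|h\|_{L^2}.
$$

Now let $h=g\mathbf 1_{A_r(w)}$, $\bar h=r^{-3}\int h$ and $h^\sharp=h\mathbf 1_{h>\Lambda\bar h}$. The set $\{h^\sharp\ne0\}$ has measure at most $r^3/\Lambda$. Also $\mathcal A_w\mathbf 1_{A_r(w)}\le Cr$ on $A_r(w)$. By Hölder's inequality,
$$
\int_{A_r(w)}(\mathcal A_wh^\sharp)^p\le(Cr)^{p-2}\big\|\mathcal A_w\big((h^\sharp)^{p/2}\big)\big\|_{L^2}^2\le Cr^p\Lambda^{-2/3}\|h\|_{L^p}^p .
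$$
Moreover $\mathcal A_w(h-h^\sharp)\le Cr\Lambda\bar h$ on $A_r(w)$. Given $\varepsilon>0$, take $\Lambda$ large and apply the inequalities of Hölder and Young:
$$
\int_{A_r(w)}(\mathcal A_wh)\,g^{p-1}\le\varepsilon r\|h\|_{L^p}^p+C_\varepsilon r^4\bar h^p .
$$
Multiply by $f(w)$, sum in $r$ and integrate in $w$. By (3.1), the first term contributes at most $2\varepsilon\int\nu g^p$. Choose $\varepsilon$ small. ∎

### Flights

On each characteristic $t\mapsto(x+tv,v)$, cut $J$ at the first times when the optical depth $\int_{t_1}^t\nu$ equals $1,2,\dots$. Call the resulting intervals *flights*. Let $\tau(t,x,v)$ be the length of the flight through $(t,x,v)$. Define
$$
S(v)=\int_{\mathbb T^d}\ \sum_{\text{flights }\Gamma}\ \sup_{t\in\Gamma}g(t,x+tv,v)^p\,dx .
$$

Since $Q^+\ge0$, the function $g\exp(\int\nu)$ is nondecreasing along characteristics. Every flight $\Gamma$ other than the last two is followed by a flight $\Gamma'$ of depth exactly one, and then
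$$
\sup_\Gamma g^p\le e^{2p}\inf_{\Gamma'}g^p\le e^{2p}\int_{\Gamma'}\nu g^p .
$$
On the last two flights, $g\le e^2g(t_2)$. Therefore
$$
\int S(v)\,dv\le C\mathcal D. \tag{3.2}
$$

**Lemma 3.3 (most flights are short).** *For $L\ge4$ and all $t\in J$, $x$, $w$, $r$,*
$$
\big|\{v:\ |v-w|<3r,\ \tau(t,x,v)>L/r\}\big|\le Cr^3/L .
$$

*Proof.* We first prove an equidistribution estimate. If $\phi(s,\cdot)$ has mean zero on $\mathbb T^3$ for every $s$, and $a\ge1$, then
$$
\int_{|u|\le3}\Big|\int_a^{2a}\phi(s,su)\,ds\Big|^2du\le C\int_a^{2a}\|\phi(s)\|_{L^2(\mathbb T^3)}^2\,ds. \tag{3.3}
$$

Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $\{|u|\le3\}$ and with $\hat\psi$ supported in $\{|\zeta|\le1/4\}$. The Fourier transform of $\psi(u)\int_a^{2a}\phi(s,su)\,ds$ is
$$
\int_a^{2a}\sum_{n\in\mathbb Z^3\setminus0}\hat\phi(s,n)\,\hat\psi(\zeta-sn)\,ds .
$$
By Cauchy–Schwarz and Plancherel, it suffices to bound $\int_a^{2a}\sum_{n\ne0}\mathbf 1_{|\zeta-sn|\le1/4}\,ds$ uniformly in $\zeta$.

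For each $s$, at most one $n$ contributes, and it has a coordinate $n_i=j\ne0$. The inequality $|\zeta_i-sj|\le1/4$ confines $s$ to an interval of length $1/(2|j|)$. It also forces
$$
\frac{2|\zeta_i|}{5a}\le|j|\le\frac{4|\zeta_i|}{3a}.
$$
The sum of $1/|j|$ over such a range is bounded by an absolute constant. This proves (3.3).

By (2.4), fix $K$ with $\iint f^K\ge\bar\rho/2$ at all times. Let
$$
\Sigma=\Big\{(t,x):\ \int f^Kdv\ge\bar\rho/4\Big\}.
$$
Since $\int f^Kdv\le CK^4$, every time slice of $\Sigma$ has measure at least some $c>0$. By (2.5), $\nu\ge c\langle v\rangle\mathbf 1_\Sigma$.

Suppose that $t+L/(2r)\in J$, and write $v=w+ru$. Apply (3.3) with $a=L/4$ to the function $\mathbf 1_\Sigma(t+s/r,\ x+sw/r+y)$ minus its mean in $y$. By Chebyshev's inequality, outside a set of $v$ of measure $Cr^3/L$,
$$
\int_0^{L/(2r)}\nu(t+s,x+sv,v)\,ds\ge c\langle v\rangle L/r .
$$
The right side is at least one outside a ball of radius $Cr/L$. For all remaining $v$, the flight ends by time $t+L/(2r)$. This conclusion is trivial if $t+L/(2r)\notin J$. The same argument applies backward in time. ∎

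### A Strichartz estimate

The next lemma is a weighted form of the kinetic Strichartz estimates of Castella and Perthame [5]. Put
$$
\alpha=\frac2{2\beta+1}\in(0,1),\qquad \mu(V)=\sup_{t<T}\int V(t,x)\,dx .
$$

**Lemma 3.4.** *Let $B^*$ be a cube of side $7r$. Let $I\subset[0,T)$ be an interval with $|I|\le\ell\le L/r$, and let $0\le V\le\rho$. For $G\ge0$,*
$$
r^4\int_I\!\int V\Big(r^{-3}\int_{B^*}G(x-tv,v)\,dv\Big)^pdx\,dt\le C_L\big(r\,\Omega(\ell)\,\mu(V)^{1/2}\big)^\alpha\|G\|^p_{L^p(\mathbb T^d\times B^*)} .
$$

*Proof.* Let $\tilde q=d/(1-\alpha)$. The relation between $q$ and $\beta$ gives
$$
1-\frac\alpha2=\alpha\beta,\qquad\frac1{\tilde q}=\frac\alpha2+\frac{1-\alpha/2}q .
$$
By interpolation, $\|V\|_{L^{1/\alpha}(I;L^{\tilde q})}\le\mu(V)^{\alpha/2}\Omega(\ell)^\alpha$. So it suffices to prove the estimate with the factor $C_Lr^\alpha\|V\|_{L^{1/\alpha}(I;L^{\tilde q})}$.

By a Galilean transformation and a rescaling of $t$ and $v$, we may assume that $r=1$, that $B^*$ is centred at zero, and that $|I|\le L$. By Jensen's inequality, replacing $G$ with $G^{p/2}$, we may take $p=2$.

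Let $UG=\int_{B^*}G(x-tv,v)\,dv$. Then $UU^*$ is a convolution in $(t,x)$. Its kernel $\kappa_s$ is the density of the image of $\mathbf 1_{B^*}dv$ under $v\mapsto sv\in\mathbb T^d$. For $|s|\le L$,
$$
\|\kappa_s\|_{L^1}\le C,\qquad\|\kappa_s\|_{L^\infty}\le C_L|s|^{-d},\qquad\text{so}\qquad\|\kappa_s\|_{L^{\tilde q'}}\le C_L|s|^{\alpha-1}.
$$
Let $2/a=1-\alpha$ and $2/b=1-1/\tilde q$. Young's inequality in $x$ and the Hardy–Littlewood–Sobolev inequality in $t$ show that $UU^*$ maps $L^{a'}_tL^{b'}_x$ to $L^a_tL^b_x$. Hence $\|UG\|_{L^a_tL^b_x}\le C_L\|G\|_{L^2}$. Hölder's inequality finishes the proof. ∎

### Proof of Proposition 3.1

Multiply the equation for $g$ by $g^{p-1}$ and integrate. All terms are finite because $(k-l)p>4$. Lemma 3.2 gives
$$
\mathcal D\le C\|g(t_1)\|^p_{L^p}+C\int_J\!\int\mathcal E .
$$
It therefore suffices to prove that, for every $\varepsilon>0$,
$$
\int_J\!\int\mathcal E\le\varepsilon\mathcal D+C_\varepsilon|J|. \tag{3.4}
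$$
We use two large parameters $L,R$ and a small parameter $\eta$.

**Step 1: exceptional velocities.** By Lemma 3.3, the set $\{\tau>L/r\}\cup\{\langle v\rangle<r/L\}$ meets $A_r(w)$ in measure at most $Cr^3/L$. By Hölder's inequality and (3.1), it contributes at most $CL^{1-p}\mathcal D$ to (3.4). It remains to treat
$$
g_r=g\,\mathbf 1_{\tau\le L/r}\,\mathbf 1_{\langle v\rangle\ge r/L}.
$$

**Step 2: cubes.** For a dyadic cube $B$ of side $r$, let $B^*$ be the concentric cube of side $7r$, and put
$$
V_B(t,x)=\int_Bf(t,x,w)\mathbf 1_{\langle w\rangle\ge\gamma r/2}\,dw .
$$
We must bound
$$
\sum_r\sum_Br^4\int_J\!\int V_B\Big(r^{-3}\int_{B^*}g_r\,dv\Big)^pdx\,dt. \tag{3.5}
$$

If $v\in B^*$ and $w$ contributes to $V_B$, then $\langle v\rangle+r\le C\langle w\rangle$. Conservation of energy gives $\mu(V_B)\le C(\langle v\rangle+r)^{-2}$. By uniform integrability, $\mu(V_B)\to0$ as $r\to0$, uniformly in $B$. Hence only finitely many cubes have $\mu(V_B)>\eta^2$.

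Choose $K$ with $\mu(\rho\mathbf 1_{\rho>K})\le\eta^2$. For each of these finitely many cubes we have $\int_{B^*}g\,dv\le C_B\rho$. So replacing $V_B$ by $V_B\mathbf 1_{\rho>K}$ for these cubes changes (3.5) by at most $C_\eta|J|$. After this replacement,
$$
\mu(V_B)^{1/2}\le C\min(\eta,\langle v\rangle^{-1})\qquad\text{for all }B\text{ and all }v\in B^*. \tag{3.6}
$$

**Step 3: sorting flights by length.** For $\ell\in L\,2^{\mathbb Z}$, define
$$
Z_\ell=\{\tau\le\ell\}\quad\text{if }\ell\le L,\qquad Z_\ell=\{\ell/2<\tau\le\ell\}\quad\text{if }\ell>L .
$$
Then $\{\tau\le L/r\}$ is the disjoint union of the sets $Z_\ell$ over
$$
\Lambda_r=\{\ell:\ L\min(1,1/r)\le\ell\le L/r\}.
$$
Define $S_\ell(v)$ like $S(v)$, using only the flights in $Z_\ell$. Then
$$
S_\ell\le S,\qquad\sum_{\ell\ge L}S_\ell\le S .
$$

Divide $J$ into consecutive intervals $I$ of length $\ell$, the last possibly shorter, and put
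$$
G_I(x,v)=\sup_{t\in I}\,(g\mathbf 1_{Z_\ell})(t,x+tv,v).
$$
For $t\in I$ we have $g\mathbf 1_{Z_\ell}\le G_I(x-tv,v)$. A flight in $Z_\ell$ meets at most three of the intervals, so $\sum_I\int G_I^p\,dx\le3S_\ell(v)$.

For nonnegative numbers $a_\ell$, Hölder's inequality gives
$$
\Big(\sum_{\ell\in\Lambda_r}a_\ell\Big)^p\le C_L\sum_{\ell\in\Lambda_r}(r\ell)^{-\alpha/2}a_\ell^p .
$$
Use this in (3.5), and apply Lemma 3.4 to $G_I\mathbf 1_{\langle v\rangle\ge r/L}$. For fixed $r$ the cubes $B^*$ have bounded overlap. By (3.6), the sum (3.5) is at most
$$
C_L\int\sum_{r\le L\langle v\rangle}\ \sum_{\ell\in\Lambda_r}(r\ell)^{-\alpha/2}\Big(r\,\Omega(\ell)\min(\eta,\langle v\rangle^{-1})\Big)^\alpha S_\ell(v)\,dv .
$$

**Step 4: summation.** If $r<1$, then $\ell\ge L$ and $\Omega(\ell)\le C\ell$. This part of the integrand is at most
$$
C\eta^\alpha\sum_{\ell\ge L}S_\ell\sum_{r\le L/\ell}(r\ell)^{\alpha/2}\le C_L\eta^\alpha S .
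$$
If $r\ge1$, then $\ell=L/r$. The terms with $1\le r\le R$ give at most $C_L(R\eta)^\alpha S$. The terms with $R<r\le L\langle v\rangle$ give at most $C_L\Omega(L/R)^\alpha S$.

Using (3.2), we obtain
$$
\int_J\!\int\mathcal E\le\Big(CL^{1-p}+C_L\Omega(L/R)^\alpha+C_L(R\eta)^\alpha\Big)\mathcal D+C_\eta|J| .
$$
Choose $L$, then $R$ by (H), and then $\eta$. This proves (3.4). ∎

## 4. Proof of Theorem 1

**Lemma 4.1.** *Suppose that $\sup_{t<T}\|g(t)\|_{L^p}<\infty$ and that $\nu\ge c_0\ge0$ on $[t_0,T)$. If $T<\infty$ or $c_0>0$, then $m_1$ and $Q^+(f,f)$ are bounded on $[t_0,T)$.*

*Proof.* Fix $j\in(13/4,\ l-11/4)$, and put
$$
a(t,x)=\|g\|_{L^p_v},\qquad b(t,x)=\|\langle v\rangle^jf\|_{L^4_v}.
$$
By Lemma 2.1(b), $Q^+(f,f)\le C\langle v\rangle^{2-l}a^2$. Duhamel's formula and Minkowski's inequality give
$$
b(t,x)\le C\|f(t_0)\|_k+C\int_0^{t-t_0}e^{-c_0s}\Big(\int\langle v\rangle^{-4(l-2-j)}a(t-s,x-sv)^8\,dv\Big)^{1/4}ds .
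$$
Since $4(l-2-j)>3$, we can apply (2.6) with exponent $p/8$. The last term is at most
$$
C\sup_t\|g(t)\|_{L^p}^2\int_0^{T-t_0}e^{-c_0s}(1+s^{-6/p})\,ds<\infty .
$$
Thus $b$ is bounded. Finally, $m_1\le Cb$ because $j>13/4$, and $Q^+(f,f)\le Cb^2$ by Lemma 2.1(b). ∎

Suppose that $T<\infty$ and $\rho\in L^\beta(0,T;L^q)$. Proposition 3.1 bounds $\|g(t)\|_{L^p}$ on $[0,T)$. Lemma 4.1 then bounds $m_1$, contradicting Lemma 2.2. This proves Theorem 1. ∎

## 5. Uniform bounds and exponential convergence

Assume the hypothesis of Theorem 2. Then (H) holds, and $T=\infty$ by Theorem 1. Every limit $M'$ in (L) has mass $\bar\rho$ and zero momentum. Its temperature is at most one by Fatou's lemma, and it is bounded below by (2.4). So these limits lie in a fixed compact family of Maxwellians. Put
$$
Y(t)=\int_t^{t+2}\!\!\iint\nu g^p .
$$

**Lemma 5.1.** *There is $c_0>0$ with the following property. For every $A$ there is $T_A$ such that, if $t\ge T_A$ and $Y(t)\le A$, then $\nu\ge c_0\langle v\rangle$ on $[t+1,t+2]$.*

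It is essential that $c_0$ does not depend on $A$.

*Proof.* By (L) and a subsequence argument, it suffices to consider $t_n\to\infty$ such that $Y(t_n)\le A$ and $f_n=f(t_n+\cdot)\to M'$. We must prove the bound for large $n$, with $c_0$ depending only on the compact family.

Hölder's inequality and $l>6$ give $m_3^p\le C\int|v-w|g(v)^p\,dv$ for every $w$. Since $m_1^2\le\rho\,m_3$,
$$
m_1^{p+1}\le\rho\,m_3^p\le C\int\nu g^p\,dv .
$$
So $e_n=\int\langle v\rangle|f_n-M'|\,dv$ is bounded in $L^{p+1}((0,2)\times\mathbb T^3)$. It tends to zero in $L^1$, by (L) and the energy bound, and hence in $L^p$. By (2.6),
$$
\int_{|v|\le1}\int_0^1e_n(t-s,x-sv)\,ds\,dv\le C\int_0^1s^{-3/p}\|e_n(t-s)\|_{L^p_x}\,ds\longrightarrow0, \tag{5.1}
$$
uniformly in $t\in[1,2]$ and $x$.

For $|v|\le1$ we have $\nu_{f_n}\le C+Ce_n$. Lemma 2.1(b), with weight $3$ and exponent $4$, also gives
$$
Q^+(f_n,f_n)\ge Q^+(M',M')-2Q^+\big(M',(M'-f_n)_+\big)\ge c-Ce_n^{1/4}.
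$$
Here $c$ and $C$ depend only on the compact family.

By (5.1), for large $n$ the integral $\int_0^1e_n(t-s,x-sv)\,ds$ is as small as we wish on at least half of the unit ball. For those $v$, Duhamel's formula on $[t-1,t]$ gives $f_n(t,x,v)\ge c'$, where $c'>0$ depends only on $c$ and $C$. Now apply (2.5). ∎

**Uniform $L^p$ bound.** Proposition 3.1 with $t_1=0$ gives $\liminf_{t\to\infty}Y(t)<\infty$. Lemma 5.1 then gives $\liminf_{t\to\infty}\|g(t)\|_{L^p}^p<\infty$. Choose $A$ larger than this limit inferior and larger than $4C_0/c_0$. Let $L=\max(2,A)$.

Suppose that $t_1\ge T_{C_0(A+L)}$ and $\|g(t_1)\|_{L^p}^p\le A$. Proposition 3.1 gives $Y\le C_0(A+L)$ on $[t_1,t_1+L-2]$. Hence $\nu\ge c_0$ on $[t_1+1,t_1+L]$. So some $t_2$ in this last interval satisfies
$$
\|g(t_2)\|_{L^p}^p\le\frac{C_0(A+L)}{c_0(L-1)}\le A .
$$
Iterating, and using Proposition 3.1 between consecutive times, we get $\sup_t\|g(t)\|_{L^p}<\infty$. Then $Y$ is bounded, and Lemma 5.1 gives
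$$
\nu\ge c_0\langle v\rangle\qquad\text{for all }t\ge t_0,
$$
for some $t_0$.

**Uniform pointwise bound.** By Lemma 4.1, $m_1$ and $Q^+(f,f)$ are bounded. Use Lemma 2.1(a) for large $|v|$, and the bound on $Q^+$ for the other $v$. We get, for some $\theta'<1$,
$$
\langle v\rangle^kQ^+(f,f)\le\nu\,\big(\theta'\|f(t)\|_k+C\big),\qquad t\ge t_0 .
$$
Duhamel's formula yields $\sup_t\|f(t)\|_k<\infty$. In particular no energy escapes to large velocities, so every limit in (L) equals $M$.

**Convergence.** The difference $h=f-M$ satisfies
$$
(\partial_t+v\cdot\nabla_x+\nu)h=2Q^+(M,h)+Q^+(h,h)-M\nu_h. \tag{5.2}
$$
Since $\|h\|_k\le C$ and $(k-l)p\ge k$, we have $\|\langle v\rangle^lh\|_{L^p_v}\le C\|h\|_{L^1_v}^{1/p}$. By Lemma 2.1(b), the right side of (5.2) is bounded in absolute value by $C\langle v\rangle^{2-l}\|h\|_{L^1_v}^{1/p}$. Duhamel's formula and (2.6) give
$$
\|h(t)\|_{L^\infty_xL^1_v}\le Ce^{-c_0t}+C\int_0^{t-t_0}e^{-c_0s}(1+s^{-3/p})\|h(t-s)\|_{L^1_{x,v}}^{1/p}\,ds,
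$$
$$
\|h(t)\|_{L^\infty_{x,v}}\le Ce^{-c_0t}+C\int_0^{t-t_0}e^{-c_0s}\|h(t-s)\|_{L^\infty_xL^1_v}^{1/p}\,ds .
$$
By (L), both left sides tend to zero. Interpolation with $\|h\|_k\le C$ gives $\|h(t)\|_l\to0$.

Since $l>6$, the norm $\|\cdot\|_l$ controls the norm in (GMM). We may therefore apply (GMM) at a late time. By Lemma 2.2, its solution coincides with $f$. So $\|h(t)\|_{L^\infty_xL^1_v}$ decays exponentially. The last display and interpolation then give
$$
\|h(t)\|_l\le Ce^{-2\lambda t}\qquad\text{for some }\lambda\in(0,1]. \tag{5.3}
$$

## 6. The tail: completion of the proof of Theorem 2

Replacing $f$ by $\bar\rho^{-1}f(t/\bar\rho,x/\bar\rho,v)$ and adjusting $\lambda$, we may assume that $\bar\rho=1$. This changes the period, which plays no role in this section.

Write $y=\langle v\rangle$. We have $|v|\le\nu_M\le\sqrt{|v|^2+3}$, and (5.3) gives $\nu_{|h|}\le Ce^{-2\lambda t}y$. Thus
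$$
y-1-Ce^{-2\lambda t}y\le\nu\le\sqrt{|v|^2+3}+Ce^{-2\lambda t}y. \tag{6.1}
$$
The upper bound and $Q^+\ge0$ prove (1.3). We prove (1.2) with barriers. The comparison argument is in the spirit of [9], and the use of a subadditive time-dependent weight comes from [14].

### Two collision bounds

Let $\mathcal KW=2Q^+(M,W)$. For a nonnegative function $W=W(y)$, put $\overline W(z)=\int_z^\infty sW(s)\,ds$. In the Carleman integral, set $w=v-r\omega$ and $\xi=v\cdot\omega$. Then
$$
\int_EW=2\pi\overline W(\langle\xi\rangle),\qquad |w|^2=|v|^2-\xi^2+(r-\xi)^2 .
$$
Combining $\pm\xi$ and using $\int_{\mathbb R}|r|e^{-(r-\xi)^2/2}dr\le\sqrt{2\pi}\langle\xi\rangle$, we find
$$
\mathcal KW(v)\le\frac4{|v|}\int_0^{|v|}z\,\overline W(z)\,e^{(z^2-y^2)/2}\,d\xi,\qquad z=\langle\xi\rangle. \tag{6.2}
$$

Let
$$
W_a=y^{-l}e^{-ay},\qquad G=y^4e^{-y^2/2}.
$$
Then $\overline{W_a}(z)\le z^2W_a(z)/(l-2)$ and $\overline G(z)=(z^4+4z^2+8)e^{-z^2/2}$. For $W_a$, the integral in (6.2) is evaluated by Laplace's method at the endpoint $\xi=|v|$. As $y\to\infty$, uniformly for $a\ge0$ in bounded sets, we get
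$$
\mathcal KW_a\le\Big(\frac4{l-2}+o(1)\Big)yW_a,\qquad\mathcal KG\le\Big(\frac23+o(1)\Big)yG. \tag{6.3}
$$

Next, suppose that $\phi\ge0$ is nondecreasing and that $\phi(y)/y^2$ is nonincreasing. Then $\phi(\langle v\rangle)\le\phi(\langle u\rangle)+\phi(\langle w\rangle)$ in the Carleman integral. Lemma 2.1(a), applied to $y^{-l}$, gives
$$
Q^+(\Psi,\Psi)\le Cy\Psi\qquad\text{for }\Psi=y^{-l}e^{-\phi(y)}, \tag{6.4}
$$
with $C$ independent of $\phi$.

### Comparison

**Lemma 6.1.** *Let $R$ and $t_0$ be sufficiently large. Suppose that $W(t,v)\ge0$ satisfies $W\ge|h|$ at $t=t_0$ and on $\{t\ge t_0,\ y\le R\}$. Suppose also that*
$$
\partial_tW+\nu W\ge\mathcal KW+Q^+(W,W)+M\nu_{|h|}\qquad\text{for }t\ge t_0,\ y>R. \tag{6.5}
$$
*Then $|h|\le W$ for $t\ge t_0$.*

*Proof.* Let $\zeta=(|h|-W)_+$ and $N=\sup_{t\ge t_0}\|\zeta(t)\|_l<\infty$. For $y>R$, (5.2) and (6.5) give
$$
(\partial_t+v\cdot\nabla_x+\nu)(|h|-W)\le\mathcal K\zeta+2Q^+(|h|,\zeta).
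$$
By (5.3), (6.1), (6.3) and (6.4), the right side is at most $\theta N\nu y^{-l}$ with $\theta<1$, provided $R$ and $t_0$ are large. Duhamel's formula gives $N\le\theta N$. ∎

### First barrier

Fix $a_0>0$ and a sufficiently small $\varepsilon>0$. Let
$$
W=\varepsilon W_{a(t)},\qquad a(t)=\min\big(c(t-t_0),a_0\big),\qquad c=\tfrac12\big(1-\tfrac4{l-2}\big).
$$
By (6.3) and (6.4), inequality (6.5) follows from
$$
\nu-cy\ge\Big(\frac4{l-2}+o(1)+C\varepsilon+C_{a_0}\varepsilon^{-1}e^{-2\lambda t}\Big)y .
$$
By (6.1), this holds when $R$ and then $t_0$ are large. The other hypotheses of Lemma 6.1 follow from (5.3). Hence, for every $a_0$ and every $\varepsilon>0$,
$$
|h(t)|\le\varepsilon W_{a_0}\qquad\text{for all sufficiently large }t. \tag{6.6}
$$

### Second barrier

For $K\ge l$ and $a\ge4K$, define
$$
P=y^{-l}e^{-\psi(y)},\qquad\psi(y)=ay-K\min(a,y).
$$
If $y\le3a/2$, then $\psi\ge\frac34ay\ge y^2/2$. So $P\le y^{-l}e^{-y^2/2}\le G$ in that range.

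We claim that
$$
\mathcal KP\le C_1(G+P)\qquad\text{for }y\ge2, \tag{6.7}
$$
with $C_1$ independent of $K$ and $a$. Since $\psi'\ge1$, we have $\overline P(z)\le zP(z)$. Put $F(z)=zP(z)e^{z^2/2}$. Then (6.2) gives
$$
\mathcal KP\le\frac4{|v|}e^{-y^2/2}\int_0^{|v|}zF(z)\,d\xi .
$$
For $z\le3a/2$ we have $zF(z)\le z^{2-l}$, which is integrable. For $z\ge3a/2$ we have $d\xi\le2\,dz$ and
$$
F'/F=z-a-(l-1)/z\ge z/4 .
$$
So the integral is at most $C+8F(y)$, which proves (6.7). Fix $K\ge l$ with $\frac34K-2\ge C_1$, and put $a_0=4K$.

The function $\phi=\min(y^2/2,\psi)$ is admissible in (6.4). The corresponding $\Psi$ satisfies
$$
\Psi\le G+P\le Ca^{l+4}\Psi,
$$
as one sees by treating $y\le4a$ and $y>4a$ separately. Therefore
$$
Q^+(G+P,G+P)\le Ca^{2l+8}y\,(G+P). \tag{6.8}
$$

Put $s=t-t_0$ and $\kappa(s)=\frac14e^{-\lambda s/2}$, and define
$$
a(t)=a_0+\int_0^s(1-\kappa),\qquad W=\varepsilon e^{-\lambda s}(G+P).
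$$
Since $a\le a_0+s$, (6.8) allows us to fix $\varepsilon$ so that $Q^+(W,W)\le\frac\kappa2yW$ for all $s\ge0$. For large $t_0$ we also have
$$
\nu\ge y-1-\tfrac\kappa2y,\qquad M\nu_{|h|}\le\varepsilon e^{-\lambda s}G .
$$
Moreover $\partial_tP=-(1-\kappa)(y-K\mathbf 1_{y>a})P$. Using $\lambda\le1$ and $P\le G$ on $\{y\le a\}$, we obtain
$$
\begin{aligned}
\frac{\partial_tW+\nu W-Q^+(W,W)}{\varepsilon e^{-\lambda s}}
&\ge\big((1-\kappa)y-2\big)G+\big((1-\kappa)K\mathbf 1_{y>a}-2\big)P\\
&\ge\big(\tfrac34y-2-K\big)G+C_1P .
\end{aligned}
$$
Since $\frac34>\frac23$, (6.3) and (6.7) show that this is at least $\mathcal K(G+P)+G$ for $y>R$, if $R$ is large. Thus (6.5) holds.

Increase $t_0$ if necessary. Then $W\ge|h|$ at $t=t_0$ by (6.6), and on $\{y\le R\}$ by (5.3). Lemma 6.1 gives $|h|\le W$ for $t\ge t_0$. Finally,
$$
P\le Cy^{-k}e^{-(a-K-1)y},\qquad a-K-1\ge(t-C)_+ .
$$
This proves (1.2) for $t\ge t_0$. For $t\le t_0$ it follows from the bound on $\|f(t)\|_k$, after enlarging $C$. Theorem 2 is proved. ∎

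## 7. One space dimension: proof of Theorem 3

Let $d=1$, and define the marginal
$$
F(t,x,\xi)=\int f(t,x,\xi,v_2,v_3)\,dv_2\,dv_3 .
$$
For a function $Z(t,x,\eta)\ge0$, put
$$
\mathcal J_Z(t,x,\xi)=\int|\xi-\eta|Z(t,x,\eta)\,d\eta,\qquad\overline{\mathcal J}_Z(t,\xi)=\int_{\mathbb T}\mathcal J_Z\,dx .
$$
We have $\int\delta\big((v-w)\cdot(v-u)\big)\,dv_2\,dv_3\le\pi$ and $\nu\ge\mathcal J_F$. Hence
$$
(\partial_t+\xi\partial_x+\mathcal J_F)F\le\rho^2. \tag{7.1}
$$
We show that $F$ is bounded uniformly in time.

Steps 1 and 2 use the interaction method of Bony [3] and Cercignani [6], in the form given by Zhu [17, §§2–3]. The additional observation is that the collision operator becomes small in $L^1$ at late times. This gives damping along every characteristic.

**Step 1: flux through a line.** Suppose that $(\partial_t+\eta\partial_x)Z=H$. Let $\chi$ be the periodic function equal to $\frac12-x$ on $(0,1)$, so that $\chi'=\delta_0-1$. Define
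$$
\Phi_Z(t,x,\xi)=\iint\chi(x'-x)\operatorname{sgn}(\eta-\xi)Z(t,x',\eta)\,dx'\,d\eta .
$$
Then $|\Phi_Z|\le\frac12\|Z(t)\|_{L^1}$, and
$$
(\partial_t+\xi\partial_x)\Phi_Z=\mathcal J_Z-\overline{\mathcal J}_Z+\Phi_H. \tag{7.2}
$$
Integrating along a characteristic over an interval $I$ gives
$$
\Big|\int_I\big(\mathcal J_Z(t,x+t\xi,\xi)-\overline{\mathcal J}_Z(t,\xi)\big)dt\Big|\le\sup_I\|Z(t)\|_{L^1}+\int_I\|H(t)\|_{L^1}\,dt. \tag{7.3}
$$

**Step 2: counting collisions.** For a compact interval $I\subset[0,T)$, define
$$
\mathcal C=\int|v-w|ff_*,\qquad X=\int|v_1-w_1|ff_*,\qquad\Delta=\int|v-w|\,|f'f'_*-ff_*| .
$$
Here $ff_*=f(v)f(w)$ and $f'f_*'=f(v')f(w')$. The integrals are over $t\in I$ and all $x,v,w,\sigma$, with the measure $d\sigma/4\pi$. Let $D(I)$ be the entropy production on $I$.

The source term in the equation for $F$ has $L^1$ norm at most $\Delta$. Multiply (7.2), with $Z=F$, by $F$ and integrate. The mass and energy bounds give
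$$
X\le C(1+|I|+\Delta).
$$
The mean of $|\sigma_1|$ over the sphere is $\frac12$, and $|v-w||\sigma_1|=|v_1'-w_1'|$. Exchanging pre- and post-collisional variables therefore gives
$$
\tfrac12\mathcal C=\int|v-w||\sigma_1|ff_*\le\Delta+X .
$$
The inequality $(a-b)^2\le\frac{a+b}2(a-b)\log\frac ab$ and Cauchy–Schwarz give $\Delta^2\le4\,\mathcal C\,D(I)$.

Since the total entropy production is finite, these three inequalities imply
$$
\mathcal C\le C(1+|I|),\qquad\Delta\le C\sqrt{D(I)(1+|I|)} .
$$
Consequently, for every $\varepsilon>0$ there is $t_0<T$ such that
$$
\Delta\le\varepsilon(1+|I|)\qquad\text{for all }I\subset[t_0,T). \tag{7.4}
$$

**Step 3: damping.** By (2.4), there is $c\in(0,1)$ such that $\overline{\mathcal J}_F(t,\xi)\ge2c\langle\xi\rangle$ at all times. Take $\varepsilon\le c$. Then (7.3) and (7.4) give
$$
\int_I\mathcal J_F(t,x+t\xi,\xi)\,dt\ge c\langle\xi\rangle|I|-\bar\rho-1,\qquad I\subset[t_0,T). \tag{7.5}
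$$

**Step 4: the source.** Let $Z=(F-K\mathbf 1_{|\eta|\le K})_+$. By (2.4), we can choose $K$ so that $\iint\langle\eta\rangle Z\,dx\,d\eta\le\varepsilon$ at all times. Then $\overline{\mathcal J}_Z\le\varepsilon\langle\xi\rangle$. The source term of $Z$ is bounded in absolute value by that of $F$. So (7.3) and (7.4) give
$$
\int_I\mathcal J_Z(t,x+t\xi,\xi)\,dt\le4\varepsilon\qquad\text{if }I\subset[t_0,T),\ |I|\le\langle\xi\rangle^{-1}. \tag{7.6}
$$

Fix $t_1\in(t_0,T)$, and let $U=\sup_{[t_0,t_1]}\|F(t)\|_{L^\infty}<\infty$. Among functions with values in $[0,U]$ and a given integral, $\mathcal J_Z(\xi)$ is smallest for $U$ times the indicator of an interval centred at $\xi$. Thus $(\int Z\,d\eta)^2\le4U\mathcal J_Z$. Since $\rho\le2K^2+\int Z\,d\eta$, we get
$$
\rho^2\le8K^4+8U\mathcal J_Z(t,x,\xi)\qquad\text{for every }\xi .
$$

Insert this in (7.1) and apply Duhamel's formula. Split the time integral into intervals of length $\langle\xi\rangle^{-1}$. By (7.5), the damping factors on these intervals decay geometrically. With (7.6), we obtain
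$$
U\le C\big(\|F(t_0)\|_{L^\infty}+K^4+\varepsilon U\big),
$$
where $C$ depends only on $c$ and $\bar\rho$. Choose $\varepsilon\le\min(c,1/(2C))$, and then fix $t_0$ and $K$. The resulting bound on $U$ is independent of $t_1$. Hence $F$ is bounded on $[0,T)$.

The same rearrangement argument gives $\rho^3\le12\|F\|_{L^\infty}^2\int\xi^2F\,d\xi$. Conservation of energy now yields $\sup_{t<T}\|\rho(t)\|_{L^3}<\infty$. Since $3>d=1$, Theorem 2 applies. ∎
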